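# Graph Isomorphism for graphs of twin-width two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graph isomorphism is known to be easy for graphs of twin-width one, and as hard as the general problem for graphs of twin-width four. We show that it can be solved in polynomial time for graphs of twin-width at most two. The result holds for every class of bounded reduced component max-leaf, and so it strictly extends the theorem of Grohe and Schweitzer on bounded clique-width. No contraction sequence is given to the algorithm, and none is computed. Instead, we split color classes along eigenspaces of small dimension, which keeps the possible permutations of the colors inside a group accessible to Luks' method. We prove that when no such split is left, the graph becomes disconnected after complementing the edges between suitable color classes. The same algorithm decides isomorphism of graphs that exclude both a fixed induced minor and a fixed complete bipartite subgraph.

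## 1 Introduction

The Graph Isomorphism Problem has a quasipolynomial-time algorithm [1], but polynomial-time algorithms are known only for restricted classes. The main examples are graphs of bounded degree [19], graphs excluding a minor [25] or a topological minor [11], and graphs of bounded clique-width [13].

Twin-width [8] is a common generalization of bounded clique-width and excluded minors. A graph has small twin-width if its vertices can be merged, two parts at a time, so that each part always has mixed adjacency to only a few other parts. The graph of these mixed adjacencies is called the red graph. Every graph has a subdivision of polynomial size and twin-width at most four [5], so isomorphism testing for twin-width four is GI-complete. On the other side, Heinrich, Lichter, Pakhomenko and Raßmann [14] show that the Weisfeiler-Leman algorithm decides isomorphism for twin-width one.

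For twin-width two, only special cases have been settled. Such graphs have bounded tree-width if they exclude a complete bipartite subgraph [6], and bounded clique-width if they exclude a semi-induced half graph [14]. This approach cannot cover the whole class, since unit interval graphs have twin-width at most two and unbounded clique-width (see [7]).

In this work we give a polynomial-time isomorphism test for all graphs of twin-width at most two (Corollary 5.4). More generally, it works whenever the trees contained in the red graphs have a bounded number of leaves (Theorem 5.3). This parameter is the *reduced component max-leaf* of Bonnet, Chang, Duron, Geniet and Kwon [7], and it is bounded on every class of bounded clique-width.

The algorithm has a second application. Excluding an induced minor does not in general make isomorphism testing easier [4]. We show that the problem becomes polynomial if some $K_{t,t}$ is also excluded as a subgraph (Theorem 5.5). This contains Ponomarenko's theorem on excluded minors [25]. It also covers $K_{t,t}$-free string graphs, to which [11] does not apply.

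Our starting point is Neuen's isomorphism test for unit square graphs [22]. That algorithm avoids computing a geometric realization. It builds a canonical partition of the vertices, together with a layered auxiliary graph whose pieces are paths and cycles and which also records the rounds of color refinement. The auxiliary graph confines the action on the partition to a group with small non-abelian composition factors. The remaining symmetries may involve large symmetric groups, and they are handled by a structure theorem for stable partitions.

We use the same division of work. In place of cycles we allow finite point sets of bounded dimension, whose symmetry groups are controlled by Jordan's theorem. Such point sets need no geometry in the input, because a canonical matrix with a dominant singular value provides one. If no such matrix exists, the coloring has a strong mixing property. Our structure theorems show that a mixing coloring of a graph from either class yields a decomposition into independent pieces, on which we recurse.

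Several other ingredients have precedents. Eigenspaces of small dimension were used for isomorphism testing in [3]. Deriving mixing and small diameter from the absence of low-dimensional representations goes back to Gowers [10] and Nikolov and Pyber [24]. Components of a graph flipped along color classes are central in [12]. Our analysis of contraction sequences adapts the construction of dominated separators in [7], and our construction of induced minors follows an idea from [16].

Section 2 collects definitions and the group-theoretic tools. Section 3 introduces mixing colorings, and Section 4 proves the structure theorems. The algorithm is assembled in Section 5, and Section 6 lists some open questions.

## 2 Preliminaries

### 2.1 Graphs

Graphs are finite, simple and non-empty. A class is *hereditary* if it is closed under induced subgraphs. Two disjoint vertex sets are *complete* if all edges between them are present, and *anticomplete* if none is. A *walk with $L$ steps* is a sequence $v_0,\dots,v_L$ in which consecutive entries are equal or adjacent. A graph $H$ is an *induced minor* of $G$ if there are disjoint connected sets $D_u\subseteq V(G)$, $u\in V(H)$, such that an edge joins $D_u$ and $D_v$ exactly when $uv\in E(H)$.

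Permutations act on the right. Let $G_1,G_2$ have vertex colorings $c_i\colon V(G_i)\to\Omega_i$, which need not be surjective. A graph isomorphism $\varphi\colon G_1\to G_2$ *realizes* a bijection $\gamma\colon\Omega_1\to\Omega_2$ if $c_2(\varphi(v))=c_1(v)^\gamma$ for all $v$.

### 2.2 Contraction sequences

Let $\mathcal P$ be a partition of $V(G)$. Its *red graph* has vertex set $\mathcal P$, and two distinct parts are adjacent if they are neither complete nor anticomplete in $G$. A *contraction sequence* starts with the partition into singletons, merges two parts in each step, and ends with $\{V(G)\}$. The graph has *twin-width at most $k$* if it has a contraction sequence whose red graphs have maximum degree at most $k$.

For $k\ge2$, let $\mathcal C_k$ be the class of graphs with a contraction sequence in which no red graph has a subgraph that is a tree with more than $k$ leaves. These are the graphs of reduced component max-leaf at most $k$. In particular, $\mathcal C_2$ is the class of graphs of twin-width at most two. Restricting a sequence to an induced subgraph creates no red edges, so $\mathcal C_k$ is hereditary.

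**Proposition 2.1** ([7]). *In a sequence witnessing $G\in\mathcal C_k$, every red-connected set of parts has at most $k$ red neighbors outside the set.*

Indeed, all these neighbors can be attached as leaves to a spanning tree of the set.

### 2.3 Stable colorings

Let $c$ be a vertex coloring of $G=(V,E)$. The two-dimensional Weisfeiler-Leman algorithm first colors each pair $(u,v)$ by $(c(u),c(v),e(u,v))$. Here $e(u,v)$ is $1$, $2$ or $3$ according to whether $u,v$ are equal, adjacent, or neither. In each round, the current color $\chi(u,v)$ is replaced by the function
$$(\alpha,\beta)\mapsto|\{w\mid \chi(u,w)=\alpha,\ \chi(w,v)=\beta\}|. \tag{2.1}$$
This function determines $\chi(u,v)$, through the term $w=u$. Hence the partition of $V^2$ stops changing after at most $|V|^2$ rounds. We call the resulting $\chi$ a *stable coloring* of $G$. The classes of the vertex coloring $v\mapsto\chi(v,v)$ are its *fibers*.

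Let $\mathcal A$ be the set of real $V\times V$ matrices that are constant on each color class of $\chi$. We write $M[Y,Z]$ for a submatrix and $J$ for an all-ones matrix.

**Proposition 2.2** (see [9]).

1. *$\mathcal A$ contains $J$, the adjacency matrix of $G$, and the diagonal indicator matrix of each fiber. It is closed under linear combinations, products, transposition, and entrywise application of arbitrary functions.*
2. *For $M\in\mathcal A$ and fibers $Y,Z$, the block $M[Y,Z]$ has constant row sums and constant column sums. The entry $M(v,v)$ depends only on the fiber of $v$.*

### 2.4 Group Theory

#### 2.4.1 Basic facts

Permutation groups are given by generators, and a coset by a group and a representative. We freely use the standard polynomial-time routines for orbits, blocks, kernels and pointwise stabilizers, and for reducing the size of generating sets [27].

**Definition 2.3.** The class $\Gamma_d$ consists of the finite groups whose non-abelian composition factors have order at most $d$.

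This class is closed under subgroups, quotients and extensions.

**Proposition 2.4** ([2], [19], [20]). *Fix $d$.*

1. *There is an $a\ge0$ such that every primitive $\Gamma_d$-group of degree $b$ has order at most $b^a$.*
2. *Given a $\Gamma_d$-group $\Gamma\le\mathrm{Sym}(\Omega)$ and $S,S'\subseteq\Omega$, the set $\{\gamma\in\Gamma\mid S^\gamma=S'\}$ can be computed in polynomial time.*

**Proposition 2.5** (Jordan, see [15]). *For every $m$ there is a $d(m)$ such that each finite subgroup of $\mathrm{GL}_m(\mathbb R)$ has an abelian normal subgroup of index at most $d(m)$. In particular, it belongs to $\Gamma_{d(m)}$.*

#### 2.4.2 Patterns

A permutation $\gamma$ of $\Omega$ acts on strings $x\colon\Omega\to\Sigma$ by $x^\gamma(\omega^\gamma)=x(\omega)$. A group $\Delta\le\mathrm{Sym}(\Sigma)$ acts on strings by replacing letters, and the two actions commute. A *pattern* is a $\Delta$-orbit of strings, given by a representative. Equality of patterns can be tested in polynomial time using pointwise stabilizers in $\Delta$.

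For trivial $\Delta$, the next lemma is Miller's hypergraph theorem [21]. Versions for cosets appear in [23, 26]. We give a proof because we need abelian composition factors of unbounded order.

**Lemma 2.6.** *Fix $d$. Given a $\Gamma_d$-group $\Gamma\le\mathrm{Sym}(\Omega)$, a group $\Delta\le\mathrm{Sym}(\Sigma)$, and multisets $\mathcal X,\mathcal Y$ of patterns, the set $\{\gamma\in\Gamma\mid\mathcal X^\gamma=\mathcal Y\}$ can be computed in polynomial time.*

*Proof.* We treat the multiplicities one after another, so we may assume that $\mathcal X$ and $\mathcal Y$ are non-empty sets. For $U\subseteq\Omega$, let $\mathcal X|_U$ be the set of restrictions of the patterns to $U$.

We solve subproblems $(K,\mathcal Y,U,W)$ in which $K\le\Gamma$, the sets $U,W$ are disjoint and $K$-invariant, $K$ stabilizes $\mathcal X|_U$, and $\mathcal Y|_U=\mathcal X|_U$. The task is to find all elements of $K$ that map $\mathcal X|_{U\cup W}$ to $\mathcal Y|_{U\cup W}$. They form the empty set or a coset. The original problem is $(\Gamma,\mathcal Y,\emptyset,\Omega)$.

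*Case 1: $|W|=1$.* Let $\mathcal D$ be the set of all patterns on $U\cup W$ whose restriction to $U$ lies in $\mathcal X|_U$. Each is obtained by appending one letter to the representative of that restriction, so $|\mathcal D|\le|\mathcal X||\Sigma|$. The group $K$ permutes $\mathcal D$, and $\mathcal D$ contains both $\mathcal X|_{U\cup W}$ and $\mathcal Y|_{U\cup W}$. Apply Proposition 2.4(2) to this action.

*Case 2: $K$ is intransitive on $W$.* Split $W$ into non-empty invariant sets $W_1,W_2$ and solve $(K,\mathcal Y,U,W_1)$. If the result is a coset $K_1\sigma$, solve $(K_1,\mathcal Y^{\sigma^{-1}},U\cup W_1,W_2)$ and multiply the answer by $\sigma$.

*Case 3: $K$ is transitive on $W$ and $|W|>1$.* Take a system of $b\ge2$ blocks on which $K$ acts primitively, and let $K_0$ be the kernel of this action. For each of the at most $b^a$ cosets $K_0\sigma$, solve $(K_0,\mathcal Y^{\sigma^{-1}},U,W)$ and multiply the answer by $\sigma$. Return the union.

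In Case 3 the orbits of $K_0$ on $W$ have size at most $|W|/b$. By induction, Case 1 is reached at most $b^a\cdot b\cdot(|W|/b)^{a+1}=|W|^{a+1}$ times. The same bound is preserved in Case 2. ∎

#### 2.4.3 Sphere-bounded towers

The following structures take the role of the circle-bounded graphs of [22].

**Definition 2.7.** An *$m$-dimensional cell* is a finite set $C$ with a coloring $g\colon C^2\to\mathbb N$ such that, for some injective map $q\colon C\to\mathbb R^m$, the inner product $\langle q(x),q(y)\rangle$ depends only on $g(x,y)$.

An *$m$-sphere-bounded tower* with *base* $\Omega_0$ consists of disjoint finite *layers* $\Omega_0,\dots,\Omega_s$ with the following data.

- Each $x\in\Omega_i$, $i\ge1$, has a *label* $\ell_x\colon(\Omega_0\cup\dots\cup\Omega_{i-1})^2\to\mathbb N$.
- Each maximal set of equally labeled elements of a layer carries a coloring that makes it an $m$-dimensional cell.

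An *isomorphism* of towers is a bijection that preserves layers, labels and cell colorings.

The maps $q$ are not part of the data. A single element always forms a cell.

**Theorem 2.8.** *Fix $m$ and let $d=d(m)$. Suppose we are given two $m$-sphere-bounded towers with the same base $\Omega_0$ and a $\Gamma_d$-group $\Gamma\le\mathrm{Sym}(\Omega_0)$. The isomorphisms whose restriction to $\Omega_0$ lies in $\Gamma$ form the empty set or a coset of a $\Gamma_d$-group, and they can be computed in polynomial time.*

*Proof.* First consider a cell $C$. Its automorphisms preserve inner products, so they act faithfully by orthogonal maps on the span of $q(C)$. Hence $\mathrm{Aut}(C)\in\Gamma_d$.

Moreover, there is a tuple of at most $m$ elements such that every element of $C$ is determined by its colors to this tuple: take elements whose images span $q(C)$. A tuple with this property can be found by exhaustive search. An isomorphism is determined by the image of the tuple, so all isomorphisms between two cells can be listed in polynomial time.

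Now proceed layer by layer. Suppose the coset for the layers below $i$ is known and non-empty. Identify these layers of the two towers by a representative, so that the coset becomes a group $\Lambda\in\Gamma_d$. An element of $\Lambda$ extends to layer $i$ exactly if, for each isomorphism type of cell, it maps the set of labels of such cells in the first tower to the corresponding set in the second. These elements are found by Lemma 2.6, with trivial $\Delta$ and with $\Lambda$ acting on pairs.

The extensions of a given element arise by choosing isomorphisms between matched cells independently. So we can lift the generators and the representative, and add generators for the automorphism groups of the cells. The new group is an extension of a subgroup of $\Lambda$ by the direct product of these automorphism groups, and therefore lies in $\Gamma_d$. ∎

## 3 Basic Properties

Fix a graph $G=(V,E)$ with $n$ vertices and a stable coloring. For fibers $Y,Z$, let $F(Y,Z)=1$ if more than half of the pairs $(y,z)\in Y\times Z$ with $y\neq z$ are edges, and let $F(Y,Z)=0$ otherwise. For vertices, $F(u,v)$ denotes the value on their fibers. The *flipped graph* $G^*$ is obtained by reversing the adjacency of all distinct $u,v$ with $F(u,v)=1$.

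**From now on, distances, walks and closed neighborhoods $N[\cdot]$ refer to $G^*$. Red graphs always refer to $G$.**

Let $M$ be the adjacency matrix of $G^*$ plus the identity. Let $B_r$ be the 0/1 matrix of the relation $\mathrm{dist}(u,v)\le r$, that is, the support of $M^r$. By Proposition 2.2, these matrices lie in $\mathcal A$.

Let $p_r(Y,Z)$ be the fraction of ones in $B_r[Y,Z]$. Then every $y\in Y$ has exactly $p_r(Y,Z)|Z|$ vertices of $Z$ within distance $r$. Put
$$C_r(Y,Z)=B_r[Y,Z]-p_r(Y,Z)\,J.$$

**Definition 3.1.** The stable coloring is *$m$-mixing* if $\|C_r(Y,Z)\|^2\le|Y||Z|/m$ for all fibers $Y,Z$ and all $0\le r\le n$. Here $\|\cdot\|$ is the operator norm.

**Lemma 3.2.** *Let the coloring be $m$-mixing, and let $Y'\subseteq Y$ and $Z'\subseteq Z$. If $B_r$ has the constant value $b$ on $Y'\times Z'$, then*
$$(b-p_r(Y,Z))^2\,|Y'||Z'|\le|Y||Z|/m.$$

*Proof.* The entries of $C_r(Y,Z)$ on $Y'\times Z'$ sum to $(b-p_r(Y,Z))|Y'||Z'|$. This sum has absolute value at most $\|C_r(Y,Z)\|\sqrt{|Y'||Z'|}$. ∎

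**Lemma 3.3.** *Let the coloring be $m$-mixing, let $n\ge2$, and let $G^*$ be connected. Then every fiber has at least $\sqrt m$ vertices, and $p_1(Y,Z)\le3/4$ for all fibers $Y,Z$.*

*Proof.* A fiber with one vertex is complete or anticomplete in $G$ to each other fiber, so its vertex would be isolated in $G^*$. Hence $|Y|\ge2$ for every fiber $Y$. Then $C_0(Y,Y)=I-J/|Y|$ has norm one, which gives $|Y|^2\ge m$. By the choice of $F$ we have $p_1(Y,Z)\le1/2$ for $Y\ne Z$, and $p_1(Y,Y)\le 1/2+1/(2|Y|)$. ∎

**Definition 3.4.** Let $0<\varepsilon<1/2$. The stable coloring is *$\varepsilon$-thin* if it is $3\varepsilon^{-3}$-mixing, $G^*$ is connected, and $p_1(Y,Z)\le\varepsilon$ for all fibers $Y,Z$.

For the rest of this section let the coloring be $\varepsilon$-thin. The *diameter* of a fiber is the largest distance between two of its vertices. Let $X$ be a fiber of smallest diameter $L$. Since $1/|X|\le p_1(X,X)\le\varepsilon$, we have $L\ge1$. Put
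$$\rho=\max\{1,\lfloor(L-1)/4\rfloor\}.$$
Then $L\le4\rho+4\le8\rho$. The next lemma says that balls are small even at a radius comparable to $L$.

**Lemma 3.5.** *$p_\rho(Y,Z)\le\varepsilon$ for all fibers $Y,Z$.*

*Proof.* For $\rho=1$ this holds by definition. Otherwise $4\rho<L$. Suppose $p=p_\rho(Y,Z)>\varepsilon$, and take any $y_1,y_2\in Y$.

Let $Z_i$ be the set of the $p|Z|$ vertices of $Z$ within distance $\rho$ of $y_i$. Let $Y_i$ be the set of vertices of $Y$ at distance more than $\rho$ from all of $Z_i$. Lemma 3.2 with $b=0$ gives $p^3|Y_i|\le\varepsilon^3|Y|/3$, so $|Y_i|<|Y|/3$.

Hence some $y\in Y$ lies outside $Y_1\cup Y_2$. It has distance at most $2\rho$ from both $y_1$ and $y_2$. Thus $Y$ has diameter at most $4\rho<L$, contrary to the choice of $X$. ∎

Call a random vertex *equidistributed* if vertices of the same fiber have the same probability. By Lemma 3.5, an equidistributed vertex lies within distance $\rho$ of any fixed vertex with probability at most $\varepsilon$.

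For $x,x'\in X$, let $W(x,x')$ be chosen uniformly from the walks with $L$ steps from $x$ to $x'$. Two walks *touch* if some entry of one is equal or adjacent to some entry of the other.

**Lemma 3.6.** *Let $x,x'$ be independent and uniform in $X$, and let $Q$ be a fixed walk with at most $L$ steps. Then $W(x,x')$ touches $Q$ with probability at most $289\varepsilon$.*

*Proof.* Let $R\in\mathcal A$ have the entries $1/M^L(u,u')$ for $u,u'\in X$, and zero elsewhere. The entry of $W(x,x')$ at position $i$ equals $v$ with probability
$$|X|^{-2}\sum_{u,u'\in X}\frac{M^i(u,v)\,M^{L-i}(v,u')}{M^L(u,u')}=|X|^{-2}\,(M^iRM^{L-i})(v,v).$$
So every entry is equidistributed by Proposition 2.2.

Let $s=\lceil\rho/2\rceil$. In both walks, mark the entries whose position is divisible by $s$. Each walk has at most $L/s+1\le17$ marked entries, and every entry is within distance $s-1$ of a marked one. If the walks touch, then a marked entry of one is within distance $2s-1\le\rho$ of a marked entry of the other. There are at most $17^2$ such pairs, and each has probability at most $\varepsilon$. ∎

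## 4 Structure of Mixing Colorings

**Definition 4.1.** A hereditary class is *$m$-decomposable* if, for every member $G$ with at least two vertices and every $m$-mixing stable coloring of $G$, the graph $G^*$ is disconnected.

We prove this property for both of our classes. In each case a counterexample would have a thin coloring, and the walks of Lemma 3.6 then lead to a contradiction.

### 4.1 Contraction sequences

We first show that a thin coloring does not allow a few neighborhoods to separate a fiber evenly.

**Lemma 4.2.** *Let the coloring be $\varepsilon$-thin. Let $U,S\subseteq V$ be such that every edge of $G^*$ with exactly one end in $U$ has an end in $N[S]$. Let $Y$ be a fiber and $\mu=|U\cap Y|/|Y|$. Then $\mu(1-\mu)\le295|S|\varepsilon$.*

*Proof.* By Proposition 2.2, all vertices of $Y$ have the same distance $s$ from $X$. Choose $P$ uniformly from all walks with $s$ steps that start in $Y$ and end in $X$. The number of these walks with the vertex $v$ at position $i$ is
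$$\Big(\sum_{y\in Y}M^i(y,v)\Big)\Big(\sum_{x\in X}M^{s-i}(v,x)\Big),$$
which depends only on the fiber of $v$. So all entries of $P$ are equidistributed. In particular, its ends are uniform in $Y$ and in $X$.

The entry at position $i$ has distance exactly $s-i$ from $X$. For a fixed vertex $w$, therefore, only three positions can carry a vertex of $N[w]$. Hence $P$ meets $N[w]$ with probability at most $3\varepsilon$.

Take two independent copies of $P$, leading from $y$ to $x$ and from $y'$ to $x'$, and join them by $W(x,x')$. This gives a walk from $y$ to $y'$. By Lemma 3.6, applied with $Q$ a single vertex, it meets $N[S]$ with probability at most $(3+289+3)|S|\varepsilon$. On the other hand, it must meet $N[S]$ if $y\in U$ and $y'\notin U$, and this event has probability $\mu(1-\mu)$. ∎

**Theorem 4.3.** *For every $k\ge2$ there is an $m$ such that $\mathcal C_k$ is $m$-decomposable.*

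*Proof.* Put
$$\delta=\frac1{2k+4},\qquad \varepsilon=\frac{\delta}{600k},\qquad m=3\varepsilon^{-3}.$$
Suppose that $G\in\mathcal C_k$ has at least two vertices and an $m$-mixing stable coloring for which $G^*$ is connected. Fix a contraction sequence witnessing $G\in\mathcal C_k$. By Lemma 3.3, every fiber has at least $1/\delta$ vertices.

*Claim 1: The coloring is $\varepsilon$-thin.*

Let $Y,Z$ be fibers. Consider the first partition in which some part $A$ contains more than a $\delta$-fraction of $Y$ or of $Z$. By symmetry assume $|A\cap Y|>\delta|Y|$. This is not the partition into singletons, and $A$ is the part just created. So $A$ contains at most $2\delta|Z|$ vertices of $Z$, and every other part contains at most $\delta|Z|$.

Thus $A$ and its red neighbors together contain at most $(k+2)\delta|Z|=|Z|/2$ vertices of $Z$. Each remaining vertex of $Z$ is complete or anticomplete to $A$ in $G$, and hence to $A\cap Y$ in $G^*$. It follows that $B_1$ has a constant value $b$ on $(A\cap Y)\times Z'$ for some $Z'\subseteq Z$ with $|Z'|\ge|Z|/4$. Lemma 3.2 gives
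$$(b-p_1(Y,Z))^2\le 4/(\delta m)\le\varepsilon^2.$$
Since $p_1(Y,Z)\le3/4$, we must have $b=0$ and $p_1(Y,Z)\le\varepsilon$. This proves the claim.

Call a part *narrow* if it is contained in $N[w]$ for some vertex $w$, and *wide* otherwise. A narrow part contains at most an $\varepsilon$-fraction of each fiber. Singletons are narrow and $V$ is wide. A *region* of a partition is the union of the parts in a component of the red graph restricted to the wide parts.

Let $\mathcal P$ be the first partition that has a region $U$ with $|U\cap Y|>\delta|Y|$ for some fiber $Y$. Let $\mathcal Q$ be the preceding partition and $A\in\mathcal P$ the new part. Every part of $\mathcal Q$ is narrow or lies in a region, so it contains at most a $\delta$-fraction of each fiber. Hence $A$ contains at most a $2\delta$-fraction of each fiber. Let $\mathcal U\subseteq\mathcal P$ be the set of parts that form $U$.

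*Claim 2: $|U\cap Y|\le|Y|/2$.*

A red-connected set of wide parts of $\mathcal P$ that avoids $A$ is also such a set in $\mathcal Q$. Its union therefore contains at most $\delta|Y|$ vertices of $Y$. In particular $A\in\mathcal U$. Every red component of $\mathcal U\setminus\{A\}$ contains a red neighbor of $A$, so there are at most $k$ of them. Hence $|U\cap Y|\le(2\delta+k\delta)|Y|=|Y|/2$.

*Claim 3: Two parts of $\mathcal P$ that are not red neighbors are complete or anticomplete in $G^*$.*

Let $u,v$ lie in the same part $D\in\mathcal P$, and suppose that $F(u,z)\ne F(v,z)$ for the vertices $z$ of some fiber $Z$. Each $z\in Z\setminus(N[u]\cup N[v])$ is then adjacent in $G$ to exactly one of $u$ and $v$. So it lies in $D$ or in a red neighbor of $D$. There are at least $(1-2\varepsilon)|Z|$ such vertices. But these at most $k+1$ parts contain at most $(k+2)\delta|Z|=|Z|/2$ vertices of $Z$, a contradiction.

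Therefore $F(u,\cdot)=F(v,\cdot)$ whenever $u$ and $v$ share a part. As $F$ is symmetric, it is constant on the product of any two parts, and the claim follows.

Now let $uv$ be an edge of $G^*$ with $u\in D\in\mathcal U$ and $v\in D'\in\mathcal P\setminus\mathcal U$. If $D$ and $D'$ were not red neighbors, Claim 3 would give $D\subseteq N[v]$, although $D$ is wide. So $D'$ is a red neighbor of $\mathcal U$. It is narrow, because $\mathcal U$ is a whole component among the wide parts.

By Proposition 2.1 there are at most $k$ such parts $D'$. Hence they are all covered by $N[S]$ for a set $S$ of at most $k$ vertices. Lemma 4.2 applies to $U$ and $S$, with $\delta<\mu\le1/2$ by Claim 2. We obtain
$$\delta/2<\mu(1-\mu)\le295k\varepsilon<\delta/2,$$
a contradiction. ∎

### 4.2 Induced minors

**Lemma 4.4.** *For every graph $H$ there is an $\varepsilon>0$ such that, for every $\varepsilon$-thin coloring, $H$ is an induced minor of $G^*$.*

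*Proof.* After adding a universal vertex to $H$, we may assume that it has no isolated vertices. Let $h$ be its number of edges and $\varepsilon=1/(289\cdot9h^2)$. Let $H'$ be obtained from $H$ by subdividing every edge twice.

Choose independent uniform vertices $x_a\in X$ for $a\in V(H')$. Given these, choose the walks $W_{ab}=W(x_a,x_b)$ for $ab\in E(H')$ independently. The walks of two disjoint edges of $H'$ are independent random variables, so by Lemma 3.6 they touch with probability at most $289\varepsilon$. There are fewer than $9h^2$ such pairs. Fix an outcome in which none of them touches.

For $u\in V(H)$, let $D_u$ be the union of the walks of the edges of $H'$ at $u$. These sets are connected, disjoint and pairwise anticomplete.

Let $uv\in E(H)$ correspond to the path $u,a,b,v$ in $H'$. The walk $W_{ab}$ leads from $D_u$ to $D_v$. It touches no other set $D_w$, and no walk of another middle edge. Take a shortest path from $D_u$ to $D_v$ whose inner vertices lie on $W_{ab}$, and assign its inner vertices to $D_u$. Doing this once for each edge of $H$ produces the required sets. ∎

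**Theorem 4.5.** *For all $H$ and $t$ there is an $m$ such that the class of graphs with no induced minor $H$ and no subgraph $K_{t,t}$ is $m$-decomposable.*

*Proof.* The class is hereditary. Take $\varepsilon$ from Lemma 4.4. By the Kővári–Sós–Turán theorem [17] there is an $n_0$ with the following property: a 0/1 matrix with at least $n_0$ rows, at least $n_0$ columns, and no $t\times t$ submatrix of ones has density at most $\varepsilon/4$. Choose an integer $m\ge\max\{n_0^2,\,3\varepsilon^{-3}\}$.

Suppose that a graph $G$ in the class has at least two vertices and an $m$-mixing stable coloring with $G^*$ connected. By Lemma 3.3, all fibers have size at least $\max\{n_0,2/\varepsilon\}$. So each block of the adjacency matrix of $G$ between two fibers has density at most $\varepsilon/4$. Hence $F=0$, $G^*=G$, and $p_1(Y,Z)\le\varepsilon/4+\varepsilon/2$ for all fibers $Y,Z$. The coloring is therefore $\varepsilon$-thin, and Lemma 4.4 finds $H$ as an induced minor of $G$, a contradiction. ∎

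## 5 Global Structure

The algorithm alternates between two steps. First it refines the coloring until it is mixing, and records the refinement in a tower. Then it recurses on the components of the flipped graph.

### 5.1 Refinement

**Theorem 5.1.** *Fix $m\in\mathbb N$. Given a graph $G$ with $n$ vertices and a coloring $c\colon V(G)\to\Omega$, one can compute in polynomial time*

- *an $m$-mixing stable coloring of $G$,*
- *an $m$-sphere-bounded tower $T$ with base $\Omega$ and $n^{O(1)}$ further elements, and*
- *a coloring $c'\colon V(G)\to T$ whose classes are the fibers.*

*We identify each fiber with its color in $T$. For any two inputs $(G_1,c_1)$ and $(G_2,c_2)$ over $\Omega$, the following holds.*

1. *If an isomorphism $\varphi\colon G_1\to G_2$ realizes $\gamma\in\mathrm{Sym}(\Omega)$, then with respect to $c_1',c_2'$ it realizes an isomorphism $T_1\to T_2$ that extends $\gamma$.*
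2. *Every isomorphism $\psi\colon T_1\to T_2$ maps fibers to fibers and preserves $F$. Moreover, $c_2'(v_2)=c_1'(v_1)^\psi$ implies $c_2(v_2)=c_1(v_1)^\psi$.*

*Proof.* Start with the tower consisting of the base alone, and with the vertex coloring $c$. Repeat the following two steps.

*Step 1: Stabilize.* Run the Weisfeiler-Leman algorithm on the current vertex coloring. For the initial pair coloring and for each round, add a layer that consists of the colors that occur. An initial color $(\alpha,\beta,e)$ gets the label with value $e$ at $(\alpha,\beta)$ and zero elsewhere. A later color gets the function (2.1) as its label, extended by zero. Distinct colors of a layer have distinct labels, so all cells are singletons. If the stable coloring is $m$-mixing, leave the loop.

*Step 2: Split.* Consider every triple $(r,Y,Z)$ that violates Definition 3.1, and let $C=C_r(Y,Z)$. The matrix $CC^{\mathsf T}$ is positive semidefinite. Its trace is at most $|Y||Z|$, and its largest eigenvalue $\theta$ exceeds $|Y||Z|/m$. So the eigenspace of $\theta$ has dimension less than $m$. Let $\Pi$ be the orthogonal projection onto this eigenspace.

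The columns of $C$ sum to zero, so $\Pi\mathbf 1=0$. Since $\Pi\neq0$, its columns are not all equal. Partition $Y$ into classes of vertices with equal columns of $\Pi$. There are at least two classes.

Color the pair formed by the classes of $y$ and $y'$ with the position of $\Pi(y,y')$ in the increasing list of distinct entries of $\Pi$. The entry $\Pi(y,y')$ is the inner product of the columns of $y$ and $y'$. So the classes form an $m$-dimensional cell.

Add a layer with an element $(r,Y,Z,Q)$ for each violating triple and each of its classes $Q$. The label of this element has value $r+1$ at $(Y,Z)$ and is zero elsewhere. The cells of this layer are exactly those just described.

The new color of a vertex $v$ is the set consisting of its fiber and all elements $(r,Y,Z,Q)$ with $v\in Q$. Add a further layer consisting of these sets. Label each by the indicator function of the pairs $(\omega,\omega)$ with $\omega$ in the set.

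Step 2 strictly refines the partition of the vertices, so the loop ends after at most $n$ iterations. Let $c'(v)$ be the final color of $(v,v)$. Add a last layer with a single element. Its label has value $1+F(Y,Z)$ on each pair of fibers $(Y,Z)$. It has value $3$ on $(Y,\omega)$ if $\omega$ is the value of $c$ on the fiber $Y$, and it is zero elsewhere. This label ensures (2).

The construction makes no choices. By induction on the layers, $\varphi$ therefore carries each element of $T_1$ to an element of $T_2$ in a way that respects labels and cell colorings. This gives (1).

There are $n^{O(1)}$ new layers, each of size $n^{O(1)}$. The matrix $CC^{\mathsf T}$ is rational. If $f$ is its minimal polynomial and $g(x)=f(x)/(x-\theta)$, then $\Pi=g(CC^{\mathsf T})/g(\theta)$. So all computations take place in $\mathbb Q(\theta)$, where exact arithmetic and comparisons take polynomial time [18]. ∎

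### 5.2 The isomorphism test

To make the recursion work, we compute all admissible permutations of the colors.

**Theorem 5.2.** *Fix $m\in\mathbb N$ and an $m$-decomposable class $\mathcal C$, and let $d=d(m)$. Suppose we are given $G_1,G_2\in\mathcal C$, colorings $c_i\colon V(G_i)\to\Omega$, and a $\Gamma_d$-group $\Gamma\le\mathrm{Sym}(\Omega)$. Then the set of all $\gamma\in\Gamma$ that are realized by an isomorphism $G_1\to G_2$ can be computed in polynomial time.*

*Proof.* The set is empty or a coset. If the graphs have different sizes, it is empty. If both have one vertex, it consists of the elements that map one given color to another. So let both have $n\ge2$ vertices.

*Passing to the towers.* Apply Theorem 5.1 to both graphs. By Theorem 2.8, compute the isomorphisms $T_1\to T_2$ that restrict to an element of $\Gamma$. If there are none, the answer is empty by Theorem 5.1(1). Otherwise they form a coset $\Gamma'\psi$ with $\Gamma'\in\Gamma_d$.

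By Theorem 5.1(1) and (2), the answer consists of the restrictions to $\Omega$ of those elements of $\Gamma'\psi$ that are realized with respect to $c_1',c_2'$. Rename the elements of $T_2$ by $\psi^{-1}$. Now both graphs are colored by the same set $\Omega'$, they have the same function $F$, and $F$ is invariant under $\Gamma'$. It remains to find the realized elements of $\Gamma'$.

*Passing to the components.* Let $\mathcal K_i$ consist of the colored subgraphs of $G_i$ induced by the components of $G_i^*$. Since $\mathcal C$ is $m$-decomposable, $|\mathcal K_i|\ge2$. Since $\mathcal C$ is hereditary, these subgraphs belong to $\mathcal C$. For such a graph $D$, let $D^\lambda$ be obtained by applying $\lambda\in\Gamma'$ to its colors. We write $\cong$ for color-preserving isomorphism.

*Claim: An element $\lambda\in\Gamma'$ is realized if and only if there is a bijection $\pi\colon\mathcal K_1\to\mathcal K_2$ with $D^\lambda\cong\pi(D)$ for all $D\in\mathcal K_1$.*

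An isomorphism that realizes $\lambda$ preserves $F$. It is therefore an isomorphism $G_1^*\to G_2^*$, and it matches the components. Conversely, vertices $u,v$ in different components of $G_i^*$ are adjacent in $G_i$ exactly if $F(u,v)=1$. As $\lambda$ preserves $F$, the isomorphisms $D^\lambda\cong\pi(D)$ combine to an isomorphism that realizes $\lambda$. This proves the claim.

*Matching the components.* Put $\Lambda(D,D')=\{\lambda\in\Gamma'\mid D^\lambda\cong D'\}$. Compute this set recursively for all $D\in\mathcal K_1$ and $D'\in\mathcal K_2$. If some member of $\mathcal K_1$ or $\mathcal K_2$ occurs in no non-empty set, the answer is empty. Otherwise the non-empty sets divide the components into classes of graphs that are isomorphic up to $\Gamma'$. Each class meets both $\mathcal K_1$ and $\mathcal K_2$, and $\pi$ must respect the classes.

Fix a class and a member $D_0\in\mathcal K_2$ of it. For members $D\in\mathcal K_1$ and $D'\in\mathcal K_2$ we have
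$$\Lambda(D',D_0)=\Lambda(D,D')^{-1}\Lambda(D,D_0).$$
So without further recursive calls we know $\Delta=\Lambda(D_0,D_0)$, and we know $\Lambda(D,D_0)$ for every member $D$ of the class, from either graph.

Each of these sets has the form $\sigma\Delta$. If permutations are read as strings $\Omega'\to\Omega'$, it is a pattern for $\Delta$. The image of this pattern under $\lambda$ is
$$\lambda^{-1}\Lambda(D,D_0)=\Lambda(D^\lambda,D_0).$$
This equals $\Lambda(D',D_0)$ if and only if $D^\lambda\cong D'$. Thus the condition of the claim, for this class, says that $\lambda$ maps one multiset of patterns to another. We impose it by Lemma 2.6, one class after the other, each time starting from the coset found so far. The result is the set of realized elements of $\Gamma'$.

*Running time.* On graphs with $n_1$ and $n_2$ vertices there are at most $2n_1n_2-1$ calls in total. This is clear for a call that does not recurse. Otherwise induction gives the bound
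$$1+\sum_{D\in\mathcal K_1,\,D'\in\mathcal K_2}\big(2|V(D)||V(D')|-1\big)\le2n_1n_2-3.$$
The recursion has depth at most $n$, and each level adds $n^{O(1)}$ elements to the set of colors. So all color sets have size at most $|\Omega|+n^{O(1)}$. All groups passed to recursive calls lie in $\Gamma_d$ for the same $d$. Hence each call takes polynomial time, apart from its recursive calls. ∎

Taking $\Gamma$ to be trivial, Theorem 5.2 decides isomorphism of colored graphs. Together with Theorems 4.3 and 4.5, this gives our results.

**Theorem 5.3.** *For every fixed $k$, the Graph Isomorphism Problem for graphs of reduced component max-leaf at most $k$ can be solved in polynomial time. No contraction sequence is required as input.*

**Corollary 5.4.** *The Graph Isomorphism Problem for graphs of twin-width at most two can be solved in polynomial time.*

**Theorem 5.5.** *For every fixed graph $H$ and every fixed $t$, the Graph Isomorphism Problem for graphs with no induced minor $H$ and no subgraph $K_{t,t}$ can be solved in polynomial time.*

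**Remark 5.6.** All three results allow vertex colors. By the usual individualization argument, one can therefore also compute an isomorphism and generators of the automorphism group in polynomial time.

**Remark 5.7.** Neither hypothesis of Theorem 5.5 can be dropped, unless graph isomorphism is in P. The 1-subdivisions of graphs contain no $K_{2,2}$, split graphs exclude $C_4$ as an induced minor, and both classes are GI-complete.

The theorem is also not a consequence of [11]. Take many disjoint paths of the same length, and for each $j$ add a vertex adjacent to the $j$-th vertex of every path. These graphs contain no $K_{2,2}$. They are string graphs, so they exclude the 1-subdivision of $K_5$ as an induced minor. Yet they contain subdivisions of arbitrarily large cliques.

## 6 Discussion

We have shown that isomorphism is decidable in polynomial time for twin-width two, for bounded reduced component max-leaf, and for graphs excluding an induced minor and a complete bipartite subgraph. One algorithm serves all these classes. The class enters only through the constant $m$ and the proof that mixing colorings give disconnected flipped graphs.

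The running time is polynomial for each fixed class, but the exponent depends on $m$ and is very large already for twin-width two. An algorithm with a small exponent would need different methods. One possibility is that the Weisfeiler-Leman algorithm of some fixed dimension identifies all graphs of twin-width two, as it does for twin-width one [14]. Our proof does not decide this, since it relies on group computations to match the components.

It would also be interesting to replace induced minors by induced subdivisions in Theorem 5.5, which would extend the theorem of Grohe and Marx [11]. Such a result would have to cover all graphs of bounded degree. Among these are connected Cayley graphs of groups without non-trivial representations of small dimension, so a splitting rule other than the spectral one would be needed.
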